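# Gabbay's separation theorem is singly exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gabbay's theorem says that every formula of linear temporal logic with Until and Since is equivalent to a Boolean combination of pure past, present and pure future formulas. We show that over discrete time this costs a single exponential. A formula with $m$ subformulas has a separated equivalent with $2^{O(m)}$ subformulas, temporal depth $O(m)$, and length $2^{O(m^2)}$ when written out as a tree. The number of subformulas is optimal up to the constant in the exponent.

The same bounds hold for eliminating past operators on infinite words, and for translating LTL on finite words into pure past LTL. We also translate counter-free deterministic ω-automata into future LTL formulas of singly exponential length. For the last two problems the best previous bounds were triply exponential.

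## 1. Introduction

### Definitions

Formulas are built from propositions in $AP$ and $\top,\bot$ using $\neg,\wedge,\vee,\mathsf U,\mathsf S$. They are evaluated at a position of a structure $w\colon I\to 2^{AP}$, where $I$ is a nonempty interval of $\mathbb Z$. This covers finite words, ω-words and bi-infinite words.

The operators are strict. Thus $\alpha\,\mathsf U\,\beta$ holds at $t$ if $\beta$ holds at some $j>t$ and $\alpha$ holds strictly between $t$ and $j$. The operator $\mathsf S$ is its mirror image. We write $\mathsf F,\mathsf G,\mathsf O$ for the usual non-strict "eventually", "always" and "once", and $\mathit{first}$ for $\neg(\bot\,\mathsf S\,\top)$.

A *future* formula contains no $\mathsf S$. It is *strictly future* if it is a Boolean combination of formulas $\alpha\,\mathsf U\,\beta$. *Past* and *strictly past* formulas are defined symmetrically. We use three measures:

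- the *size* is the number of distinct subformulas;
- the *length* is the number of nodes in the syntax tree;
- the *depth* is the nesting depth of temporal operators.

Passing to or from the syntax with next, previous and non-strict Until and Since changes size and depth by a constant factor. Passing from strict to non-strict operators at most doubles the length.

### Previous results

Gabbay [7] proved separation by a rewriting procedure for which no elementary bound is known; see the survey [8]. To our knowledge, the best previous bounds were as follows.

- **Separation and past elimination.** Laroussinie, Markey and Schnoebelen [9] proved an exponential lower bound. Boker, Lehtinen and Sickert [4] record that no elementary upper bound was known for past elimination on ω-words, and that an earlier published bound was erroneous. Oliveira and Rasga [12] obtain doubly exponential separation for a fragment.
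- **Pastification.** This is the translation of future formulas into past formulas, on finite words or for safety and co-safety properties. The best general bound is triply exponential, due to De Giacomo, Di Stasio, Fuggitti and Rubin [5]. Artale et al. [1] report it as still the best in 2026, and give singly exponential algorithms for the fragments LTL[X,F] and LTL[X,G]. On finite words there is an exponential lower bound [2].
- **Counter-free automata to future LTL.** Wilke [14] gives a doubly exponential translation on finite words. For deterministic ω-automata, [4] gives doubly exponential depth and triply exponential length, building on the cascades of Maler and Pnueli [11].

### New results

**Theorem 1 (separation).** Let $\varphi$ have size $m$, length $\ell$, and $n$ distinct subformulas whose main connective is temporal. In time $2^{O(n)}\mathrm{poly}(m)$ one can compute a DAG for a formula
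$$\bigvee_{i=1}^{4^n}(\pi_i\wedge\rho_i\wedge\psi_i)$$
that is equivalent to $\varphi$ at every position of every structure. Here $\pi_i$ is strictly past, $\rho_i$ is propositional and $\psi_i$ is strictly future.

The formula has depth at most $2n+1$. It is obtained from a formula of size $2^{O(n)}$ and length $2^{O(n^2)}$ by replacing atoms with propositional formulas of size $O(m)$ and length $O(\ell)$. In particular, it has size $2^{O(m)}$ and length $2^{O(m^2)}$.

**Corollary 2.** Let $\varphi$ have size $m$ and be evaluated at the first position. Each of the following can be computed in time $2^{O(m)}$, with size $2^{O(m)}$, length $2^{O(m^2)}$ and depth $O(m)$.

1. A future formula equivalent to $\varphi$ at the first position of every finite word and ω-word.
2. A past formula that holds at the last position of a finite word exactly when the word satisfies $\varphi$.
3. A formula $\mathsf G\pi$ (respectively $\mathsf F\pi$), with $\pi$ a past formula, defining the same ω-language as $\varphi$, provided that language is a safety (respectively co-safety) language.

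The size bound $2^{O(m)}$ in Theorem 1 and in items 1 and 2 is optimal up to the constant in the exponent.

**Theorem 3 (automata).** Every counter-free deterministic Muller automaton or finite automaton with $N\geq2$ states over $\Sigma=2^{AP}$ is equivalent to a future formula of depth $O(N^3\log N)$, size $2^{O(N^3\log N)}\mathrm{poly}(|\Sigma|)$ and length $2^{O(N^6\log^2N)}\mathrm{poly}(|\Sigma|)$.

### Method and credit

Our method has a parallel in the work of Bergsträßer, Cotterell and Lin [3] on the succinctness of transformers. They treat Until and Since as hard-attention heads that copy a value from the nearest marked position. They also remove an exponential from the translation of transformers to LTL. To do so, they enumerate the values a layer can produce, write one formula per value, and use temporal operators only to select positions.

We also enumerate values, one head at a time. The difficulty here is that a head may look in the direction the target logic forbids. We handle this by cutting the word at the head's marked positions, in the tradition of Wilke [14], and evaluating each piece under both values the head might return. Each head then multiplies the size by a constant.

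This step substitutes a family of formulas into itself, so it appears to double the depth, which would make the length doubly exponential. The main new ingredient is a grading under which the depths telescope. Each head in fact adds only two to the depth.

## 2. Two transformations

In Sections 2 and 3, all formulas are future formulas without the constants $\top,\bot$. Let $\Phi$ be such a formula over a set $A$ of atoms.

**Lemma 4 (cut-off).** Let $h\notin A$. There is a formula $\Phi^h$ over $A\cup\{h\}$ with the following property. Let $\sigma$ be an ω-word, or a finite word whose last position satisfies $h$. Let $j$ be the first position $\ge i$ satisfying $h$. Then $\Phi^h$ holds at $i$ iff $\Phi$ holds at the start of
$$\sigma_i\cdots\sigma_j\,\emptyset^\omega .$$
If $j$ does not exist, this word is replaced by $\sigma_i\sigma_{i+1}\cdots$.

*Proof.* Leave atoms unchanged and commute with Boolean connectives. Put
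$$(\alpha\,\mathsf U\,\beta)^h=\begin{cases}\neg h\wedge\big((\alpha^h\wedge\neg h)\,\mathsf U\,\beta^h\big)&\text{if }\emptyset^\omega\not\models\beta,\\ h\vee\big(\alpha^h\,\mathsf U\,(\beta^h\vee(h\wedge\alpha^h))\big)&\text{if }\emptyset^\omega\models\beta.\end{cases}$$
By induction, $\alpha^h$ and $\beta^h$ give the values of $\alpha$ and $\beta$ in the cut word at positions $i,\dots,j$.

In the first case, a witness for $\alpha\,\mathsf U\,\beta$ must lie in $(i,j]$, which is what the formula says. In the second case, $\alpha\,\mathsf U\,\beta$ also holds if $j$ exists and $\alpha$ holds throughout $(i,j]$. The formula expresses this: if $i<j$ and its Until has a witness beyond $j$, then $j$ is also a witness. ∎

For an ω-word $\sigma$ over $2^A$, the *paired word* has atoms $A\times\{0,1\}$. Its $i$-th letter contains $(g,b)$ iff $g\in\sigma_{2i+b}$.

**Lemma 5 (pairing).** There are formulas $\Phi^{\langle0\rangle},\Phi^{\langle1\rangle}$ such that $\Phi^{\langle b\rangle}$ holds at position $i$ of the paired word iff $\Phi$ holds at position $2i+b$ of $\sigma$.

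*Proof.* Put $g^{\langle b\rangle}=(g,b)$ and commute with Boolean connectives. For $\gamma=\alpha\,\mathsf U\,\beta$ put
$$\gamma^{\langle1\rangle}=(\alpha^{\langle0\rangle}\wedge\alpha^{\langle1\rangle})\;\mathsf U\;\big(\beta^{\langle0\rangle}\vee(\alpha^{\langle0\rangle}\wedge\beta^{\langle1\rangle})\big),$$
$$\gamma^{\langle0\rangle}=\beta^{\langle1\rangle}\vee(\alpha^{\langle1\rangle}\wedge\gamma^{\langle1\rangle}).$$
The first formula distinguishes whether the witness is the first or second member of a later pair. The second unfolds Until by one step. ∎

Both transformations run in linear time on a DAG. By inspection, they also have the following property.

> **Path property.** Each root-to-leaf path in the new syntax tree arises from a path in the old tree by replacing each $\mathsf U$ with at most five connectives, at most one of which is $\mathsf U$. A path ending in $g$ or $(g,b)$ arises from a path ending in $g$. A path ending in the new atom $h$ arises from an initial part of a path to some atom.

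## 3. Removing one head

### Summaries

In this section a *word* is finite or of length ω. A *factorization* is an infinite sequence $u_0,u_1,\dots$ of possibly empty words in which every word following an infinite word is empty. Its product $u_0u_1\cdots$ is again a word.

A *summary* over an alphabet $\Sigma$ consists of the following.

- A finite set $\mathcal T$ of named *tests*. A test $f$ maps words over $\Sigma$ to $\{0,1\}$ and satisfies $f(\varepsilon)=0$. We write $\mathcal T(u)=\{f\in\mathcal T:f(u)=1\}$.
- For each $f\in\mathcal T$, a formula $\Phi_f$ with atoms in $\mathcal T$ such that, for every factorization,
$$f(u_0u_1\cdots)=1\iff \mathcal T(u_0)\,\mathcal T(u_1)\cdots\models\Phi_f. \tag{1}$$

Applying (1) to a tail of the factorization shows that $\Phi_f$ at position $i$ computes $f(u_iu_{i+1}\cdots)$. The *size* of a summary is $|\mathcal T|$ plus the size of a shared DAG for all the $\Phi_f$.

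A summary is *$(d,\lambda)$-graded* if there are ranks $r\colon\mathcal T\to\{1,\dots,d\}$ with the following property. Put
$$D(f,g)=r(f)-r(g)+1.$$
Whenever $g$ occurs in $\Phi_f$, we have $r(g)\le r(f)$. Moreover, every path from the root of $\Phi_f$ to $g$ contains at most $D(f,g)$ occurrences of $\mathsf U$ and at most $\lambda D(f,g)$ connectives in total.

### Heads

A *head* $H$ over $\Sigma$ consists of a direction (left or right), a set of *marked* letters, and a value in $\{0,1\}$ for each marked letter.

For $b\in\{0,1\}$, the word $H^b(w)$ over $\Sigma\times\{0,1\}$ is obtained by annotating each position of $w$ with the value of the nearest marked position strictly in that direction. If there is no such position, the annotation is $b$.

For a left head, write
$$H^b(w)=P^b(w)\,R(w),$$
where $P^b(w)$ ends at the first marked position, inclusive. If nothing is marked, then $P^b(w)=H^b(w)$ and $R(w)=\varepsilon$. Every annotation in $P^b(w)$ equals $b$, and $R(w)$ does not depend on $b$.

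Each head has two basic tests. The test $h(w)$ says that $w$ has a marked position. For a right head, $e(w)$ says that $w$ has a first marked position and its value is 1. For a left head, $e(w)$ says that $w$ has a last marked position and its value is 1.

**Lemma 6 (main lemma).** Let $H$ be a head over $\Sigma$. Let $\mathcal T$ be a $(d,\lambda)$-graded summary over $\Sigma\times\{0,1\}$ of size $s$, where $d,\lambda\ge0$. In time $O(s+1)$ one can construct a $(d+2,\lambda+4)$-graded summary over $\Sigma$ of size $O(s+1)$. Its tests are $h$, $e$ and, for $f\in\mathcal T$ and $b\in\{0,1\}$:

- $f^b=f\circ H^b$, if $H$ is a right head;
- $f^b=f\circ P^b$ and $f^*=f\circ R$, if $H$ is a left head.

*Proof.* All the listed tests vanish on $\varepsilon$. Abbreviate
$$\Diamond\theta=(\neg\theta)\,\mathsf U\,\theta,\qquad \mathsf X\theta=(h\wedge\neg h)\,\mathsf U\,\theta .$$
These mean "at some later position" and "at the next position".

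Say that a path *costs at most $c$* if it has at most $c$ occurrences of $\mathsf U$ and at most $(\lambda+4)c$ connectives. Cost bounds add when paths are concatenated. For the grading, we must show that each path from the root of a new formula $\Phi_p$ to an atom $q$ costs at most $D(p,q)$. The condition $r(q)\le r(p)$ will be visible from the formulas.

In both cases put $\Phi_h=h\vee\Diamond h$ and $r(h)=1$. This satisfies (1), and its paths cost at most 1. Fix a factorization $w=u_0u_1\cdots$ and write $v_i=u_{i+1}u_{i+2}\cdots$.

**Case 1: right head.** Put $r(e)=1$, $r(f^b)=r(f)+2$, and
$$\Phi_e=e\vee\big(\neg h\wedge((\neg h)\,\mathsf U\,e)\big).$$
This says that the first factor containing a mark satisfies $e$, so (1) holds. Its paths cost at most 1.

The word $H^b(w)$ has the factorization $H^{c_0}(u_0),H^{c_1}(u_1),\dots$, where $c_i=e(v_i)$ if $h(v_i)=1$, and $c_i=b$ otherwise. The bit $c_i$ is computed at position $i$ by $C^b$, where
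$$C^0=\mathsf X\Phi_e,\qquad C^1=\mathsf X(\Phi_e\vee\neg\Phi_h).$$
Therefore, by (1) for $\mathcal T$, we may take
$$\Phi_{f^b}=\Phi_f\big[\,g:=(C^b\wedge g^1)\vee(\neg C^b\wedge g^0)\ \text{ for all }g\in\mathcal T\,\big].$$

Consider an old path to $g$, and put $D=D(f,g)\geq1$. Extending it to $g^0$ or $g^1$ adds two Boolean connectives, so the result costs at most $D=D(f^b,g^c)$. Extending it to $h$ or $e$ adds at most nine connectives, at most two of which are $\mathsf U$. Since $\lambda D+9\le(\lambda+4)(D+2)$, the result costs at most
$$D+2\le r(f)+2=D(f^b,h)=D(f^b,e).$$

**Case 2: left head.** Put
$$r(e)=2,\qquad r(f^b)=r(f),\qquad r(f^*)=r(f)+2.$$

*The test $e$.* Let $\theta=e\wedge\neg\Diamond h$ and $\Phi_e=\theta\vee\Diamond\theta$. This says that some factor satisfies $e$ and no later factor contains a mark, so (1) holds. Paths to $e$ cost at most 1, and paths to $h$ cost at most 2.

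*The tests $f^b$.* If $u_j$ is the first factor containing a mark, then $P^b(w)$ has the factorization
$$P^b(u_0),\dots,P^b(u_j),\varepsilon,\varepsilon,\dots .$$
If no factor contains a mark, it has the factorization $P^b(u_0),P^b(u_1),\dots$. Since $\mathcal T(\varepsilon)=\emptyset$, Lemma 4 shows that
$$\Phi_{f^b}=(\Phi_f)^h\,[\,g:=g^b\ \text{ for all }g\in\mathcal T\,]$$
satisfies (1). By the path property, paths to $g^b$ cost at most $D(f,g)=D(f^b,g^b)$. Paths to $h$ cost at most $r(f)=D(f^b,h)$.

*The tests $f^*$.* Define
$$z_i=\begin{cases}P^{e(u_i)}(v_i)&\text{if }h(u_i)=1,\\ \varepsilon&\text{otherwise.}\end{cases}$$
We claim that
$$R(u_0),\ z_0,\ R(u_1),\ z_1,\ \dots \tag{2}$$
is a factorization of $R(w)$.

A factor $u_i$ without marks contributes two empty words. Suppose $u_i$ contains a mark. Then $R(u_i)z_i$ covers the positions after the first mark of $u_i$, up to and including the first mark in a later factor. If no later factor has a mark, it covers all remaining positions. These blocks partition the positions after the first mark of $w$.

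The annotations are also correct. For positions in $R(u_i)$, the nearest mark to the left lies inside $u_i$. For positions in $z_i$, it is the last mark of $u_i$, whose value is $e(u_i)$. Finally, if $R(u_i)$ is infinite then $v_i$ is empty, and if $z_i$ is infinite then $v_i$ has no marks. In either case all later words in (2) are empty. This proves the claim.

At position $i$, the bit $g(R(u_i))$ is the atom $g^*$. The bit $g(z_i)$ is computed by
$$Z_g=h\wedge\big((e\wedge\mathsf X\Phi_{g^1})\vee(\neg e\wedge\mathsf X\Phi_{g^0})\big).$$
Applying (1) to the factorization (2), and then Lemma 5, shows that we may take
$$\Phi_{f^*}=(\Phi_f)^{\langle0\rangle}\,\big[\,(g,0):=g^*,\ (g,1):=Z_g\ \text{ for all }g\in\mathcal T\,\big].$$

By the path property, a path from the root to $g^*$, or to the root of a substituted $Z_g$, costs at most $D(f,g)$. For $g^*$ this suffices, since $D(f,g)=D(f^*,g^*)$. Inside $Z_g$ there are three possibilities.

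- The path ends at a displayed $e$. This adds at most four Boolean connectives, so the total cost is at most $D(f,g)+1\le D(f^*,e)$.
- The path ends at an $h$ outside $\Phi_{g^0}$ and $\Phi_{g^1}$. This adds at most six connectives, at most one of which is $\mathsf U$. The total cost is at most $D(f,g)+2\le D(f^*,h)$.
- The path reaches the root of $\Phi_{g^b}$ after four connectives, one of which is $\mathsf U$, and continues to an atom $q$. The total cost telescopes:
$$D(f,g)+1+D(g^b,q)=r(f)-r(q)+3=D(f^*,q).$$

This proves the grading.

In both cases we apply a constant number of linear-time transformations to the shared DAG and add a constant number of nodes per test. The size and time bounds follow. ∎

## 4. Proof of Theorem 1

Assume $n\geq1$. List the temporal subformulas as $\tau_1,\dots,\tau_n$, with each one after its own temporal subformulas. Write $\tau_k=\alpha_k\,\mathsf U\,\beta_k$ or $\tau_k=\alpha_k\,\mathsf S\,\beta_k$, and put
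$$\xi_k=\beta_k\vee(\alpha_k\wedge\tau_k).$$
For a bit vector $y$, let $\theta[y]$ be the propositional formula obtained from $\theta$ by replacing each maximal temporal subformula $\tau_j$ with the constant $y_j$. The formulas $\alpha_k[y]$ and $\beta_k[y]$ depend only on $y_1,\dots,y_{k-1}$.

**Lemma 7.** For each $k$ and each $x\in\{0,1\}^n$ there is a formula $\Psi_{k,x}$ such that:

1. $\Psi_{k,x}$ is strictly future if $\tau_k$ is an Until, and strictly past if $\tau_k$ is a Since.
2. At every position where $\xi_j$ has value $x_j$ for all $j<k$, the formulas $\Psi_{k,x}$ and $\tau_k$ have the same value.
3. $\Psi_{k,x}$ satisfies the bounds on depth, size, length and construction time in Theorem 1.

*Proof.* By reversing time, it suffices to treat the case where $\tau_k$ is an Until.

*Step 1: the heads.* Let $\Sigma_0$ consist of $2^{AP}$ and auxiliary letters $\#_{j,b}$, for $1\le j\le n$ and $b\in\{0,1\}$. Put $\Sigma_j=\Sigma_0\times\{0,1\}^j$. Define a head $H_j$ over $\Sigma_{j-1}$, looking right if $\tau_j$ is an Until and left otherwise.

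- For $a\in2^{AP}$, the letter $(a,y)$ is marked iff $a\models(\neg\alpha_j\vee\beta_j)[y]$. Its value is the truth value of $\beta_j[y]$ on $a$.
- The letter $(\#_{i,b},y)$ is marked iff $i=j$. Its value is then $b$.

Start with the empty summary $\mathcal T_n$ over $\Sigma_n$, which is $(0,0)$-graded. For $j=n,\dots,1$, apply Lemma 6 to $\mathcal T_j$ and $H_j$ to obtain $\mathcal T_{j-1}$. The resulting summary $\mathcal T_0$ has size $2^{O(n)}$ and is $(2n,4n)$-graded.

Each formula of $\mathcal T_0$ therefore has depth at most $2n$ and at most $8n^2$ connectives on any path. Since every connective has at most two arguments, its length is $2^{O(n^2)}$.

Let $E_j$ be the map $H_j^0$ if $H_j$ looks right, and the map $R$ of $H_j$ if it looks left. Let $e_k$ be the basic test $e$ of $H_k$. By Lemma 6, $\mathcal T_0$ contains the test
$$f=e_k\circ E_{k-1}\circ\dots\circ E_1 .$$

*Step 2: what $f$ computes.* Fix a structure $w$ and a position $t$ at which $\xi_j$ has value $x_j$ for all $j<k$. Let $v$ be the part of $w$ strictly after $t$. Let $v^{(j)}$ be $v$ annotated with the truth values that $\tau_1,\dots,\tau_j$ have in $w$.

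For $j<k$, the semantics gives
$$v^{(j)}=\begin{cases}H_j^0(v^{(j-1)})&\text{if $\tau_j$ is an Until,}\\ H_j^{x_j}(v^{(j-1)})&\text{if $\tau_j$ is a Since.}\end{cases}$$
Indeed, unmarked positions satisfy $\alpha_j\wedge\neg\beta_j$, so the nearest marked position decides $\tau_j$. A Since that finds no mark inside $v$ takes the value of $\xi_j$ at $t$. In the same way, $e_k(v^{(k-1)})$ is the value of $\tau_k$ at $t$.

Let $u$ be the word listing the letters $\#_{j,x_j}$, in increasing order of $j$, for those $j<k$ such that $\tau_j$ is a Since. We claim that for each $j<k$, the word $E_j\cdots E_1(uv)$ consists of the letters of $u$ with index greater than $j$, with some annotation, followed by $v^{(j)}$.

This follows by induction on $j$. If $H_j$ looks right, the auxiliary prefix does not affect the annotation of $v$. If $H_j$ looks left, the first letter is marked with value $x_j$ and the other auxiliary letters are unmarked. So $R$ deletes the first letter and annotates the rest with default $x_j$.

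Taking $j=k-1$, we conclude that $f(uv)$ is the value of $\tau_k$ at $t$.

*Step 3: a formula over $AP$.* Each $g\in\mathcal T_0$ is a basic test composed with maps of the form $H^b$, $P^b$ or $R$. On a one-letter word, the first two kinds of map attach the bit $b$, and $R$ returns $\varepsilon$. Hence on letters $a\in2^{AP}$, the value $g(a)$ is given by a propositional formula $\widehat g$ of one of the forms
$$\bot,\qquad(\neg\alpha_j\vee\beta_j)[y],\qquad\beta_j[y].$$
The formula $\widehat g$ and the constant $g(u)$ can both be computed in polynomial time.

Consider the factorization $u,w(t+1),w(t+2),\dots$ of $uv$, padded with empty words if $v$ is finite. We regard the factor $u$ as sitting at position $t$. Apply Lemma 4 to $\Phi_f$ with a fresh atom $\mathit{last}$, and then replace:

- each atom $g\in\mathcal T_0$ outside the scope of every $\mathsf U$ by the constant $g(u)$;
- every other occurrence of $g\in\mathcal T_0$ by $\widehat g$;
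- $\mathit{last}$ by $\neg(\bot\,\mathsf U\,\top)$.

Call the result $\Psi_{k,x}$. It is strictly future. When it is evaluated at $t$, atoms of the first kind are read at $t$, and atoms of the second kind are read strictly after $t$. The cut-off accounts for the padding. By (1), its value is therefore $f(uv)$.

Its depth is at most $2n+1$. Before the formulas $\widehat g$ are inserted, it has size $2^{O(n)}$ and paths with $O(n^2)$ connectives, and hence length $2^{O(n^2)}$. ∎

We now claim that $\varphi$ is equivalent to
$$\bigvee_{x,y\in\{0,1\}^n}\Big(\varphi[y]\ \wedge\ \bigwedge_{k=1}^n\big(x_k\leftrightarrow\xi_k[y]\big)\ \wedge\ \bigwedge_{k=1}^n\big(y_k\leftrightarrow\Psi_{k,x}\big)\Big). \tag{3}$$
Here $1\leftrightarrow\theta$ stands for $\theta$, and $0\leftrightarrow\theta$ stands for $\neg\theta$.

Fix a position. If $x$ and $y$ are the true values of the $\xi_k$ and $\tau_k$ there, then both large conjunctions hold, by Lemma 7.

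Conversely, suppose that both hold for some $x,y$. We show by induction on $k$ that $x_k$ and $y_k$ are the true values. If this is so for all smaller indices, Lemma 7 shows that $y_k$ is the value of $\tau_k$. Since $\xi_k[y]$ depends only on $y_1,\dots,y_k$, the bit $x_k$ is then the value of $\xi_k$.

Exactly one pair $(x,y)$ therefore satisfies both conjunctions, and for this pair $\varphi[y]$ has the same value as $\varphi$. This proves the equivalence.

Grouping the conjuncts in (3) gives the required separated form. Formula (3) combines $O(n4^n)$ formulas that are propositional or come from Lemma 7, so the stated bounds hold. The bounds in terms of $m$ follow from $n\le m$ and $\ell<2^m$. ∎

## 5. Proof of Corollary 2, and optimality

**Item 1.** Separate $\varphi$ and replace every outermost Since by $\bot$, which is its value at the first position.

**Item 2.** The formula $\chi=\mathsf O(\mathit{first}\wedge\varphi)$ holds at any given position iff $\varphi$ holds at the first. Separate $\chi$ and replace every outermost Until by $\bot$, which is its value at the last position.

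**Item 3.** We use the classical route from separation to past normal forms (cf. [10]). Let $\varphi$ define a safety language $L$. This means that an ω-word belongs to $L$ iff each of its prefixes has an extension in $L$.

Separate $\chi$ as $\bigvee_i(\pi_i\wedge\rho_i\wedge\psi_i)$. Keep only the disjuncts that hold at some position of some ω-word, and let $\pi$ be the disjunction of their parts $\pi_i\wedge\rho_i$.

If a nonempty prefix has an extension in $L$, then its last position satisfies $\pi$. Conversely, suppose its last position satisfies a retained $\pi_i\wedge\rho_i$. Appending a suffix that makes $\psi_i$ true gives a word in $L$. Hence $\mathsf G\pi$ defines $L$.

By the proof of (3), each disjunct is equivalent to a formula of size $O(m)$, namely $\chi$ together with prescribed values for its $\tau_k$ and $\xi_k$. The standard tableau [10] decides its satisfiability in time $2^{O(m)}$. The co-safety case follows by negation. ∎

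**Optimality.** This argument is due to [6, 9]. We repeat it to show that it bounds size as well as length. The formula
$$\varphi_n=\mathsf G\Big(\bigwedge_{i=1}^n\big(p_i\leftrightarrow\mathsf O(\mathit{first}\wedge p_i)\big)\ \to\ \big(p_0\leftrightarrow\mathsf O(\mathit{first}\wedge p_0)\big)\Big)$$
has size $O(n)$. Suppose a future formula $\psi$ of size $s$ is equivalent to it at the first position. Then $\mathsf G\psi$ says that any two positions with the same address $(p_1,\dots,p_n)$ agree on $p_0$. By [13], this property has a nondeterministic Büchi automaton with $2^{O(s)}$ states.

For each function $A\colon\{0,1\}^n\to\{0,1\}$, let $u_A$ list all addresses, with $p_0$ given by $A$. The word $u_Au_B^\omega$ is accepted iff $A=B$. So accepting runs on the words $u_A^\omega$ are in pairwise different states after the first block. This gives $2^{O(s)}\ge2^{2^n}$, and hence $s=\Omega(2^n)$.

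The bound applies to separation, since a separated formula yields such a $\psi$. It also holds on finite words, using $u_Au_B$.

On finite words, replacing $\mathsf G$ by its past counterpart and evaluating at the last position makes $\varphi_n$ a past formula for the same language. Reversing time then gives the lower bound for item 2, as in [2].

## 6. Proof of Theorem 3

Let $Q$ be the state set. Write $qu$ for the state reached from $q$ on the word $u$, and $Iu=\{qu:q\in I\}$ for $I\subseteq Q$. *Counter-free* means that $qu^k=q$ with $k\ge1$ implies $qu=q$.

Theorem 1 is exponential only in the number of *temporal* subformulas. We therefore describe the run using few Since formulas and arbitrarily large Boolean combinations.

**Proposition 8.** There are past formulas $\theta_q$, for $q\in Q$, with $O(N^3\log N)$ distinct temporal subformulas in total, such that $\theta_q$ holds at position $t$ of $a_1a_2\cdots$ iff the automaton is in state $q$ after reading $a_1\cdots a_t$.

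Given the proposition, a Muller condition $\mathcal M$ is expressed by
$$\bigvee_{M\in\mathcal M}\Big(\bigwedge_{q\in M}\mathsf{GF}\theta_q\wedge\bigwedge_{q\notin M}\neg\mathsf{GF}\theta_q\Big).$$
On finite words, we instead say that the last position satisfies $\theta_q$ for some accepting $q$. Either formula has only $O(N)$ further temporal subformulas.

Apply Theorem 1, replace the outermost Since formulas by $\bot$, and write each substituted propositional formula in disjunctive normal form. This gives Theorem 3.

It remains to prove Proposition 8. As in the holonomy decomposition (see [11]), we work with images of the state set.

### Signals and lookups

A *signal* assigns to each input word a sequence $z(0),z(1),\dots$ in a finite set. The value $z(0)$ is fixed, and for $t\ge1$ each possible value of $z(t)$ is defined by a past formula. The input letter is a signal, with a dummy value at time 0. Any pointwise function of signals is a signal and needs no new temporal subformulas.

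Let $c$ be a Boolean signal with $c(0)=1$. A *lookup* returns, at time $t\geq1$, the value $z(s)$ at the latest $s<t$ with $c(s)=1$. Encode the values of $z$ in binary, with $z(0)$ encoded by zeros. Each bit of the lookup is then
$$(\neg c)\ \mathsf S\ (c\wedge\text{that bit of }z).$$
In particular, one lookup gives the previous value of a signal. Together with a pointwise choice, one lookup also gives the value at the latest $s\le t$ with $c(s)=1$.

All values looked up below have $O(N\log N)$ bits. They are flags, subsets of $Q$, partial maps on $Q$, or chains of subsets of $Q$. A chain is encoded by recording, for each state, the first member that contains it. It therefore suffices to use $O(N^2)$ lookups.

**Lemma 9 (transport).** Let $J$ be a signal whose values are nonempty subsets of $Q$. Let a Boolean signal designate certain times as *starts*, including time 0. Suppose that $J(t)=J(t-1)a_t$ whenever $t$ is not a start.

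Let $s(t)$ be the latest start $\le t$. Then the map
$$\delta(t)\colon J(s(t))\to J(t),\qquad q\mapsto q\,a_{s(t)+1}\cdots a_t,$$
is a signal obtainable with $O(N)$ lookups.

*Proof.* Consider the graph on nonempty subsets of $Q$ with edges $I\to Ia$. If $I$ and $I'$ lie in the same strongly connected component, then all words $u$ with $Iu=I'$ induce the same map on $I$. To see this, fix $v$ with $I'v=I$. The word $uv$ permutes $I$, so by counter-freeness it fixes $I$ pointwise. Hence $u$ acts as the inverse of the bijection $v\colon I'\to I$.

Give the components distinct numbers in $[0,2^N)$ so that numbers never decrease along edges. Let $\nu(t)$ be the number of the component of $J(t)$.

For $0\le j\le N$, call $t$ a *$j$-start* if it is a start or if
$$\lfloor\nu(t)/2^j\rfloor\ne\lfloor\nu(t-1)/2^j\rfloor.$$
One lookup of $J(t-1)$ makes all these conditions signals. Let $s_j(t)$ be the latest $j$-start $\le t$, and let $\delta_j(t)\colon J(s_j(t))\to J(t)$ be the map induced by the intervening letters. Then $\delta_N=\delta$.

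The sets $J(s_0(t))$ and $J(t)$ lie in one component, so they determine $\delta_0(t)$. This takes one lookup.

Suppose $\delta_j$ is available, and put $s=s_j(t)$. Every $(j+1)$-start is a $j$-start. So if $s$ is a $(j+1)$-start, then $\delta_{j+1}(t)=\delta_j(t)$.

Otherwise, consider the interval $[s_{j+1}(t),t]$. On it, $\lfloor\nu/2^j\rfloor$ is nondecreasing and takes at most two values. Thus $s$ is the only $j$-start in this interval after its left endpoint. It follows that $\delta_{j+1}(t)$ is $\delta_j(s-1)$, followed by the action of $a_s$, followed by $\delta_j(t)$.

A constant number of lookups therefore gives $\delta_{j+1}$ from $\delta_j$. ∎

### Proof of Proposition 8

The sets
$$\mathcal C(t)=\{Q\,a_{s+1}\cdots a_t:0\le s\le t\}$$
form a chain under inclusion. They satisfy
$$\mathcal C(0)=\{Q\},\qquad \mathcal C(t)=\{Q\}\cup\{Ia_t:I\in\mathcal C(t-1)\}.$$
Let $\mathcal C_r(t)$ consist of the members with at least $r$ elements. We have $\mathcal C_N(t)=\{Q\}$. For $r=N-1,\dots,1$, we obtain $\mathcal C_r$ from $\mathcal C_{r+1}$ with $O(N)$ lookups.

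Let $J(t)$ be the smallest member of $\mathcal C_{r+1}(t)$. Declare $t$ a start if $t=0$ or $|J(t-1)a_t|\le r$.

*Suppose $t>0$ is a start.* Then $\mathcal C_r(t)$ is determined by $\mathcal C_{r+1}(t-1)$ and $a_t$. Indeed, the only other possible contribution comes from a set $I\in\mathcal C(t-1)$ with $|I|=|Ia_t|=r$. In that case $Ia_t\subseteq J(t-1)a_t$, and the latter set has at most $r$ elements. The two sets are equal, so $I$ contributes nothing new.

*Suppose $t$ is not a start.* Every member of $\mathcal C_{r+1}(t-1)$ contains $J(t-1)$. Its image therefore contains $J(t-1)a_t$, which has more than $r$ elements. This has two consequences:

- $J(t)=J(t-1)a_t$, so Lemma 9 applies and provides the signal $\delta$.
- An $r$-element member of $\mathcal C(t)$ can only be the image of an $r$-element member of $\mathcal C(t-1)$.

By induction from the latest start, $\mathcal C(t)$ has an $r$-element member exactly when $\mathcal C(s(t))$ has one, say $I$, and $\delta(t)(I)$ still has $r$ elements. That image is then the member. It is defined because $I\subseteq J(s(t))$. One further lookup of $\mathcal C_r(s(t))$ therefore gives $\mathcal C_r(t)$.

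After $O(N^2)$ lookups we have $\mathcal C_1(t)$, whose smallest member is $Qa_1\cdots a_t$. Apply Lemma 9 to this member, with time 0 as the only start. This yields the whole map $q\mapsto qa_1\cdots a_t$, and in particular the current state. ∎

## 7. What remains open

Measured by the number of subformulas, the cost of separation, past elimination and finite-word pastification is $2^{\Theta(m)}$. Measured by tree length it is also singly exponential, but we have only located the exponent between $\Omega(m)$ and $O(m^2)$. We prove no matching lower bound for Theorem 3. All our results concern discrete time.
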